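\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\kg}{\mathfrak{g}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ci}{\mathcal{I}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cq}{\mathcal{Q}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\ql}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\ep}{\epsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Aut}{\mathrm{Aut}}
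\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\pr}{\mathrm{pr}}

\title{\bf On the global behavior of nilpotent orbital integrals and the zeta functions of distinguished orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over the function field of a curve of genus $g$, the contribution of a distinguished nilpotent orbit to the trace formula is governed by a zeta function, which in general has no Euler product. The zeta functions of cubic, quartic and quintic covers are examples. We prove an analogue of Weil's theorem for all of them, in large characteristic. The zeta function is assembled from the generating series of the number of points attached to the nilpotent affine Springer fibers, the dual series, and polynomials of degree $O(g)$ with bounded Frobenius weights. Its denominator is bounded in terms of nilpotent orbits and is independent of the curve. On the critical line it is at most $c^{g+1}$, where $c$ depends only on the root system.
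\end{abstract}

\tableofcontents

\section{Introduction}

Let $k=\mathbb{F}_{q}$, $F=k(\!(\ep)\!)$ and $\co=k[\![\ep]\!]$. Let $G$ be a split adjoint semisimple group of rank $w$. The characteristic $p$ of $k$ is assumed to exceed a bound depending only on the root system. Let $\zeta$ be a cocharacter taking the values $0$ or $1$ on the simple roots, and let $\kg=\bigoplus\kg_{i}$ be its grading. We suppose that the grading is \emph{distinguished}, that is, $\dim\kg_{0}=\dim\kg_{1}$. By Bala and Carter, such gradings correspond to the distinguished nilpotent orbits \cite{cm}. Put
$$
M=Z_{G}(\zeta),\qquad V=\kg_{1},\qquad n=\dim V.
$$
The group $M$ has finitely many orbits in $V$. The open one $V^{\circ}$ lies in the distinguished orbit, and the stabilizer $A$ of a fixed point $e\in V^{\circ}$ is finite. The complement of $V^{\circ}$ is a hypersurface. Let $f_{1},\dots,f_{r}$ be the equations of its components. They are relative invariants, with characters $\chi_{i}$ and degrees $\delta_{i}$.

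Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $k$. For $d\in\bz_{\ge0}^{r}$, let $\cq_{d}$ be the stack of pairs $(E,s)$, where $E$ is an $M$-bundle on $C$ and $s\in H^{0}(C,V_{E})$, such that $f_{i}(s)$ is nonzero with divisor of degree $d_{i}$ for all $i$. Counting points with the usual weights $1/|\Aut|$, and writing $|d|=\sum d_{i}$, we define
$$
Z(x)=\sum_{d}|\cq_{d}(k)|\,q^{-|d|/2}\,x_{1}^{d_{1}}\cdots x_{r}^{d_{r}}.
$$
With $x_{i}=q^{1/2-s_{i}}$, this is the zeta function of $(M,V)$ in the sense of Sato and Shintani \cite{ss}. Its critical line is the torus $|x_{i}|=1$. For $G=\mathrm{PGL}_{2}$ it is the zeta function of $C$. For the orbits $G_{2}(a_{1})$, $F_{4}(a_{3})$ and $E_{8}(a_{7})$, the spaces $V$ are those which parametrize covers of degree $3$, $4$ and $5$.

Our interest in $Z$ comes from the trace formula. Chen \cite{chen} reduces the weighted orbital integrals of the split elements of $\mathfrak{gl}_{n}$ to nilpotent ones. He deduces that their generating series are rational, with denominators controlled by the nilpotent orbits. The nilpotent terms themselves are the input of such reductions, and globally they carry arithmetic coefficients. Hoffmann \cite{hoffmann} proposes to express both by prehomogeneous zeta functions; see \cite{fhw} for $G_{2}(a_{1})$. In our setting, the term of the orbit of $e$ for the unit test function is a truncation of the divergent series $q^{n(g-1)}Z(q^{-1/2},\dots,q^{-1/2})$. The nilpotent terms also govern the counting of Hitchin bundles \cite{cl}. For $\mathrm{GL}_{n}$ that count is known in terms of the zeta function of $C$ \cite{schiffmann}. In general one meets the functions $Z$, and one would like to know how much of Weil's theorem survives for them.

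We begin with the local theory. Let $P\supset M$ be the parabolic subgroup defined by $\zeta$, with unipotent radical $N$. For $v\in V^{\circ}(F)$ we have $N(F)\cdot v=v+\kg_{\ge2}(F)$. So the parabolic reduction along $P$ maps the affine Springer fiber of the nilpotent element $v$ onto
$$
X_{v}=\{h\in M(F)/M(\co)\mid h^{-1}v\in V(\co)\}.
$$
This set is the union of the finite sets $X_{v,u}$, $u\in\bz^{r}_{\ge0}$, on which $\val f_{i}(h^{-1}v)=u_{i}$. They depend only on the $A$-torsor $a$ over $F$ defined by $v$, so we write $X_{a,u}$. If $a$ is not of this form, we take $X_{a,u}$ to be empty. Let
$$
I_{a}(x)=\sum_{u}|X_{a,u}|\,q^{-|u|/2}x^{u}.
$$
For a real cocharacter $\lambda$ of $M$, put
\begin{equation}\label{delta}
\Delta(\lambda)=\sum_{\alpha(\zeta)=1}|\alpha(\lambda)|-\sum_{\alpha(\zeta)=0}|\alpha(\lambda)|,
\end{equation}
where $\alpha$ runs over the roots of $G$. Let $O\ne V^{\circ}$ be an $M$-orbit in $V$, and let $(v,h,v')$ be an $\mathfrak{sl}_{2}$-triple with $v\in O$, $h\in\kg_{0}$ and $v'\in\kg_{-1}$. Set
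$$
\lambda_{O}=2\zeta-h,\qquad d_{O}=(\langle\chi_{i},\lambda_{O}\rangle)_{i},\qquad \kappa_{O}=\tfrac12\Delta(\lambda_{O}),
$$
and
$$
D(x)=\prod_{O\ne V^{\circ}}(1-q^{-\kappa_{O}}x^{d_{O}}),\qquad D^{\vee}(x)=\prod_{O\ne V^{\circ}}(1-q^{\kappa_{O}}x^{d_{O}}).
$$

\begin{mainthm}[\S\ref{local}]\label{main local}
All the $\kappa_{O}$ are positive, and $D(x)I_{a}(x)$ is a polynomial. For each $u\neq0$ we have $|X_{a,u}|=O(q^{(|u|-1)/2})$ as $q$ grows.
\end{mainthm}

The series $I_{a}$ is the trace of Frobenius on a series of virtual sheaves. Dualizing these sheaves gives a second series $I_{a}^{\vee}$, defined in \S\ref{series}. If the counts are polynomial in $q$, this amounts to replacing $q$ by $q^{-1}$.

\begin{mainthm}[\S\ref{duality}]\label{main global}
The product $D(x)D^{\vee}(x)Z(x)$ is a polynomial, of degree at most $2g\delta_{i}+2\deg_{x_{i}}D$ in $x_{i}$. If $C$ has two rational points, then
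$$
Z(x)=\sum_{a,\,a'\in H^{1}(F,A)}\frac{I_{a}(x)\,I^{\vee}_{a'}(x)\,N_{a,a'}(x)}{|\Aut\,a|\,|\Aut\,a'|},
$$
where $N_{a,a'}$ is a polynomial of degree at most $2g\delta_{i}$ in $x_{i}$. Its coefficient of $x^{d}$ is $(-1)^{|d|}$ times the trace of Frobenius on a single cohomology group, and all the eigenvalues have absolute value between $q^{-w/2}$ and $q^{w/2}$.
\end{mainthm}

The dimensions of these groups are given in proposition \ref{euler}. For $\mathrm{PGL}_{2}$, the three factors are $(1-q^{-1/2}x)^{-1}$, $(1-q^{1/2}x)^{-1}$ and the Weil polynomial of $C$. The weight bound is exactly what is needed for our main estimate.

\begin{mainthm}[\S\ref{duality}]\label{main bound}
There is a constant $c$, depending only on the root system of $G$, such that for every $q$ as above and every curve $C$,
$$
|Z(x)|\le c^{\,g+1}\qquad\text{for }|x_{1}|=\dots=|x_{r}|=1.
$$
\end{mainthm}

In particular $|Z(x)|\le q^{\varepsilon(g+1)}$ as soon as $q\ge c^{1/\varepsilon}$, which is the Lindel\"of bound in the genus aspect over large constant fields. For $r=1$ it follows that $|\cq_{d}(k)|$ is a sum of polar terms up to the square-root error $c^{g+1}q^{d/2}$. This holds for every $d$, however small compared with $g$ (corollary \ref{count}).

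The closest earlier work is that of Chang \cite{chang}. For covers of degree $3$, $4$ and $5$ he constructs the stacks $\cq_{d}$ as spaces of quasimaps in the sense of \cite{ckm,cck}. From Igusa's explicit local zeta functions he deduces that the branch maps are small in degrees $3$ and $4$, and in degree $5$ assuming a conjecture. He also relates the count over the affine line to the local count by Poincar\'e duality. We follow him in the use of these stacks and of duality. Over $\bq$, a subconvex bound for binary cubic forms in the $t$-aspect is due to Hough and Lee \cite{hl}.

The proof uses no explicit local zeta function. Theorem \ref{main local} comes from the inequality $\Delta>0$, and it implies that $\cq_{d}$ is semismall over a symmetric power of $C$. We then mark two points of $C$, and impose an extension by zero at the first and a direct image at the second. As in Beilinson's basic lemma \cite{beilinson}, the resulting cohomology lies in one degree. This is a geometric form of the classical choice of a test function which vanishes on the singular set at one place, and whose Fourier transform does so at another. Lusztig's theory of graded Lie algebras shows that the direct image raises weights by at most $w$. Finally, the homogeneity of the local integrals shows that $I^{\vee}=O(q^{-w/2})$ on the critical line, and the two powers of $q$ cancel.

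\subsection*{Notations and conventions}

\paragraph*{The characteristic}
The data $G,\zeta,e,f_{i}$, and a resolution of singularities chosen in \S\ref{series}, are defined over $\bq$. We invert finitely many primes so that they have good reduction, $A$ is \'etale, $m=|A|$ is invertible, and the theory of $\mathfrak{sl}_{2}$-triples and orbits is that of characteristic $0$. Finitely many further primes are excluded in the proof of proposition \ref{euler}. The letter $c$ denotes positive constants depending only on the root system.

\paragraph*{The orbits}
The cocharacter $\lambda_{O}$ fixes $v$. By the theory of $\mathfrak{sl}_{2}$, its weights are $\le0$ on the kernel of $\km\to V$, $Y\mapsto[Y,v]$, and $>0$ on the cokernel. Let $-\tau$ and $\sigma$ be its traces on these two spaces. Then
\begin{equation}\label{sigma tau}
\mathrm{tr}(\lambda_{O}\mid T_{v}O)=\tau,\qquad \mathrm{tr}(\lambda_{O}\mid V)=\sigma+\tau,\qquad 2\kappa_{O}=\sigma-\tau .
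\end{equation}
In particular $\lambda_{O}\ne0$. Each $f_{i}$ restricts to a nonzero polynomial on a $\lambda_{O}$-stable transversal slice at $v$, so $d_{O}\in\bz_{\ge0}^{r}$.

The determinant $f(v)$ of $\km\to V$ vanishes exactly outside $V^{\circ}$. Suppose that $O$ has codimension one, and let $y$ be a transversal eigenvector of $\lambda_{O}$. Then $[\lambda_{O},v+ty]=\sigma ty$, so $f$ has a simple zero along $O$. Hence we may take $f=f_{1}\cdots f_{r}$. It follows that $|\delta|=n$ and $\prod\chi_{i}=\det_{V}$.

\paragraph*{The stacks}
Let $\xx=[V/M]$. It contains $[V^{\circ}/M]=BA$ as an open substack. Let $\ci=\mathrm{Map}(B\mu_{m},BA)$, which is \'etale and proper over $k$. An $A$-torsor over $F$ extends uniquely to the $m$-th root stack of $\mathrm{Spec}\,\co$, and it is determined by its restriction to the closed gerbe. We thus identify $\ci(k)$ with the groupoid of $A$-torsors over $F$.

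Over $\bar k$, the stack $\mathrm{Map}(B\mu_{m},\xx)$ is the disjoint union of the $[V^{b}/M^{b}]$, for $b:\mu_{m}\to M$ up to conjugacy. Let $\cj$ be the union of the components which meet $\ci$. The inclusion $j:\ci\to\cj$ is open, dense and affine. For a point $a$ of $\ci$, we write $L_{a}$ for the local system $a_{*}\ql$. It is self-dual, and its trace function is $|\Aut\,a|$ times the indicator function of $a$.

\paragraph*{The sheaves}
We fix a prime $\ell\nmid mp$, independent of $p$, and an isomorphism $\ql\cong\bc$. All sheaves are mixed and all functors are derived. We use freely the theory of weights and of perverse sheaves \cite{weil2,bbd}. Let $K(\ci)$ and $K(k)$ be the Grothendieck groups of sheaves on $\ci$ and on $\mathrm{Spec}\,k$. A class is determined by its trace functions over the finite extensions of $k$. We write $q^{s}$ for the class of $\ql(-s)$, $s\in\frac12\bz$, and ${}^{\vee}$ for the linear dual. The direct image $\int:K(\ci)\to K(k)$ commutes with ${}^{\vee}$, and on traces it is the sum over $a\in\ci(k)$ with weights $1/|\Aut\,a|$.

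\section{The nilpotent affine Springer fibers}\label{local}

\subsection{An inequality for distinguished gradings}

Functions of the form (\ref{delta}) occur in the distinction between good, ugly and bad gauge theories of Gaiotto and Witten \cite{gw}, and in the temperedness criterion of Benoist and Kobayashi \cite{bk}. The next proof is the only place where we use the list of distinguished orbits.

\begin{prop}\label{positive}
We have $\Delta(\lambda)>0$ for every $\lambda\ne0$.
\end{prop}

\begin{proof}
We may assume that $G$ is simple. If $\lambda\ne0$ is central in $M$, the second sum in (\ref{delta}) is zero and the first is not. This settles the regular orbit, hence type $A$. In the other cases it suffices to show that $\Delta(\lambda)\ge0$, with equality only for central $\lambda$.

For finite multisets $Y,Z$ of real numbers, put
$$
S(Y,Z)=\sum_{y,z}|y-z|,\qquad \rho(Y)=\tfrac12S(Y,Y),\qquad R(Y)=\max Y-\min Y,
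$$
and let $N_{Y}(s)$ be the number of $y\le s$. We have $S(Y,Z)=\int N_{Y}(|Z|-N_{Z})+N_{Z}(|Y|-N_{Y})$. With $\eta=|Z|-|Y|$, this gives
\begin{equation}\label{energy}
E(Y,Z):=S(Y,Z)-\rho(Y)-\rho(Z)=\int(N_{Z}-N_{Y})(N_{Z}-N_{Y}-\eta)\,ds.
\end{equation}
For $\eta\in\{0,1\}$ the integrand is nonnegative. If moreover $E(Y,Z)=0$ and $Z$ is constant, then $Y$ is constant with the same value.

\smallskip
\emph{Types $B$, $C$, $D$.} Let $Y_{i}$ be the multiset of weights of $\lambda$ on the $i$-eigenspace of $\zeta$ in the standard representation, so that $Y_{-i}=-Y_{i}$. The Jordan blocks of $e$ have distinct sizes, all odd in the orthogonal case and all even in the symplectic case. Thus $i\in\bz$ or $i\in\frac12+\bz$ respectively, and $|Y_{i}|-|Y_{i+1}|\in\{0,1\}$ for $i\ge0$. Writing $\kg$ as an exterior or symmetric square, we find in the two cases
\begin{align*}
\Delta&=\sum_{i\ge0}E(Y_{i+1},Y_{i})+\sum_{y\in Y_{0}}|y|,\\
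\Delta&=\sum_{i>0}E(Y_{i+1},Y_{i})+\tfrac12E(Y_{-1/2},Y_{1/2})+\sum_{y\in Y_{1/2}}|y|.
\end{align*}
All the terms are nonnegative. If they vanish, then all the $Y_{i}$ are zero, by induction on $i$.

\smallskip
For the exceptional types we use the tables of \cite[\S8.4]{cm}, with Bourbaki's numbering of the simple roots. Put $t_{i}=|\alpha_{i}(\lambda)|$.

\emph{Small Levi subgroups.} The representations $\Sym^{1},\Sym^{2},\Sym^{3}$ of the $\mathrm{SL}_{2}$ of $\alpha_{i}$ contribute at least $t_{i},2t_{i},4t_{i}$ to the first sum in (\ref{delta}). This gives the following lower bounds.
$$
\begin{array}{lll}
\text{orbit}&\text{simple roots of }M&\text{first sum}\\ \hline
G_{2}(a_{1})&\alpha_{1}&4t_{1}\\
F_{4}(a_{1})&\alpha_{3}&3t_{3}\\
F_{4}(a_{2})&\alpha_{1},\alpha_{3}&\max(3t_{1},4t_{3})+t_{3}\\
E_{6}(a_{1}),E_{7}(a_{1}),E_{8}(a_{1})&\alpha_{4}&3t_{4}\\
E_{7}(a_{2}),E_{8}(a_{2})&\alpha_{4},\alpha_{6}&2t_{4}+2\max(t_{4},t_{6})+t_{6}
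\end{array}
$$
The second sum is $2\sum t_{i}$, over the simple roots of $M$. It is smaller than the bound unless these $t_{i}$ vanish.

\smallskip
\emph{The orbit $F_{4}(a_{3})$.} The weights on $V$ are $\pm t_{1}/2+y_{a}+y_{b}$, $1\le a\le b\le3$, with $y_{1}\ge y_{2}\ge y_{3}$. The second sum is $2t_{1}+4R$, where $R=y_{1}-y_{3}$. Each $s=y_{a}+y_{b}$ contributes $\max(t_{1},2|s|)$ to the first sum. Use $2|s|$ for $s=2y_{1},\,2y_{3},\,y_{1}+y_{2},\,y_{2}+y_{3}$, and $t_{1}$ for the other two values. This gives $\Delta\ge2R$. If $R=0$, then $\Delta\ge4t_{1}$.

\smallskip
\emph{The orbit $E_{8}(a_{7})$.} Here $\Delta=S(X,\Sigma)-2\rho(X)-2\rho(Y)$, where $|X|=4$, $Y=\{y_{1}\ge\dots\ge y_{5}\}$ and $\Sigma=\{y_{a}+y_{b}\}_{a<b}$. With $a=N_{X}$ and $b=N_{\Sigma}$, we have
$$
S(X,\Sigma)-2\rho(X)=\int(2a^{2}+2a-2ab+4b)\,ds.
$$
For $b=0,\dots,10$, the minimum of the integrand over the integers $0\le a\le 4$ is
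$$
0,4,8,10,12,12,12,10,8,4,0,
$$
which is $2\min(b,10-b,2)+2\min(b,10-b,4)$. The integral of $\min(b,10-b,l)$ is the sum of the $l$ largest elements of $\Sigma$ minus the sum of the $l$ smallest. It is at least $2(y_{1}-y_{5})+(y_{2}-y_{4})$ for $l=2$. For $l=4$, the pairs $12,13,14,23$ and $45,35,25,34$ give at least $3(y_{1}-y_{5})+(y_{2}-y_{4})$. As $2\rho(Y)=8(y_{1}-y_{5})+4(y_{2}-y_{4})$, we get $\Delta\ge2(y_{1}-y_{5})$. If $Y$ is constant, then $\Delta\ge4\sum_{x\in X}|x-2y_{1}|$.

\smallskip
\emph{The other orbits in type $E$.} Now $\alpha_{2}$ is a root of $M$ and $\alpha_{4}$ is not. The grading cuts the two long arms of the diagram, viewed as $\mathfrak{gl}_{3}$ and $\mathfrak{gl}_{w-3}$, into blocks. Starting from $\alpha_{4}$, the block sizes are:
$$
\begin{array}{lll}
(2,1)&(2,1,\dots,1)\text{ or }(2,2,1)&E_{6}(a_{3}),E_{7}(a_{3}),E_{8}(a_{3}),E_{8}(a_{4})\\
(2,1)&(3,1),(3,1,1)\text{ or }(3,2)&E_{7}(a_{4}),E_{8}(b_{4}),E_{8}(a_{5})\\
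(3)&(3,1),(3,1,1)\text{ or }(3,2)&E_{7}(a_{5}),E_{8}(b_{5}),E_{8}(a_{6})\\
(3)&(4,1)&E_{8}(b_{6}).
\end{array}
$$
Let $Y,Z$ be the weights on the first blocks of the two arms, $l=|Z|$ and $t=t_{2}$. After a translation and a change of sign on one arm, the summand of $V$ containing $\alpha_{4}$ has the weights $y-z$ and $y-z-t$. Hence
$$
\Delta=E(Y,Z)+E(Y,Z+t)-2t+T_{Y}+T_{Z}.
$$
For each arm, $T$ is the sum of the $S(B,B')$ over consecutive blocks, minus $2\rho(B)$ for each block $B$ other than the first.

If an arm has at least two blocks, then $T\ge R(B)$ for every block $B$ of it. This is clear if the later blocks have size $1$. Otherwise let $R,R'$ be the ranges of the first two blocks, and let $S$ be their term. For $(2,2,1)$ we have $T\ge S-R'$ and $S\ge\max(R+R',2R')$. For $(3,2)$ we have $T=S-2R'$ and $S\ge\max(2R+R',3R')\ge R+2R'$.

Put $\nu=N_{Z}-N_{Z+t}$, so that $\int\nu=lt$. If $|Y|=l$, then (\ref{energy}) gives $E(Y,Z)+E(Y,Z+t)\ge lt$, whence
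$$
\Delta\ge(l-2)t+T_{Y}+T_{Z}\ge0.
$$
Suppose that $\Delta=0$. Then $T_{Y}=T_{Z}=0$. For $l=2$, all the blocks are constant, so $\Delta\ge2t$ and $t=0$. For $l=3$, we get $t=0$, the blocks of the second arm are constant, and $E(Y,Z)=0$ makes $Y$ constant.

If $|Y|=l-1$, we use $i(i-1)+i'(i'-1)\ge2\max(i-i'-1,0)$ for integers $i,i'$. The support of $\nu$ has measure $t+\Gamma$, where $\Gamma$ is the sum of the $\min(\gamma,t)$ over the $l-1$ gaps $\gamma$ of $Z$. So $E(Y,Z)+E(Y,Z+t)\ge2(l-1)t-2\Gamma$, and
$$
\Delta\ge(l-3)t+\big((l-1)t-\Gamma\big)+(T_{Z}-\Gamma)+T_{Y}.
$$
The four terms are nonnegative, because $\Gamma\le R(Z)\le T_{Z}$. Suppose that $\Delta=0$. For $l=4$ we get $t=\Gamma=T_{Z}=0$ and conclude as before. For $l=3$ we get $T_{Y}=0$, so $Y=\{y,y\}$. Then $E(Y,Z)\ge2|z-y|$, with $z$ the median of $Z$, and so $E(Y,Z)+E(Y,Z+t)\ge2t$. Hence $T_{Z}=0$ and $2t=\Gamma=0$. In every case $\lambda$ is central.
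\end{proof}

\subsection{The generating series}\label{series}

Let $\mu=q^{-n}|M(k)|=\prod_{i=1}^{w}(1-q^{-n_{i}})$, where the $n_{i}$ are the fundamental degrees of $M$. They satisfy $\sum n_{i}=(n+w)/2$. Let $v\in V^{\circ}(F)$ have class $a$. The map $h\mapsto h^{-1}v$ from $M(F)$ onto $M(F)v$ has degree $|\Aut\,a|$ and Jacobian $|f|$. Giving $V(\co)$ the volume $1$, we get
\begin{equation}\label{igusa}
\mu\, I_{a}(x)=|\Aut\,a|\int_{V(\co)\cap M(F)v}\ \prod_{i}(q^{1/2}x_{i})^{\val f_{i}(y)}\,dy.
\end{equation}
The following argument adapts the one by which Igusa \cite{igusa} locates the poles of such integrals.

\begin{lem}\label{denominator}
The series $D(x)I_{a}(x)$ is a polynomial.
\end{lem}

\begin{proof}
Replace the indicator function of $V(\co)$ in (\ref{igusa}) by an arbitrary $\Phi\in\cc_{c}^{\infty}(V(F))$. Let $\Lambda(\Phi)$ be the resulting Laurent series, taken modulo Laurent polynomials. Then $\Lambda$ vanishes on $\cc_{c}^{\infty}(V^{\circ}(F))$, and
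$$
\Lambda(\Phi(h^{-1}\,\cdot\,))=\psi(h)\Lambda(\Phi),\qquad \psi(h)=\prod_{i}(q^{-1/2}x_{i})^{\val\chi_{i}(h)}.
$$
Add the orbits $O$ to $V^{\circ}$ one at a time, keeping the union open. Suppose that a polynomial multiple $\Lambda'$ of $\Lambda$ vanishes on the functions supported in the union of the previous orbits. On the enlarged union, it factors through $\cc_{c}^{\infty}(O(F))$.

The $M(F)$-orbits in $O(F)$ are open. Let $M(F)/H$ be one of them, with base point $v_{0}$. The pull-back of $\Lambda'$ to $\cc_{c}^{\infty}(M(F))$ is integration against $\psi$, times a fixed series. Translating on the right by $h\in H$, we see that this series is killed by $\psi(h)-|\det(h\mid T_{v_{0}}O)|$. Take $h=\lambda_{O}(\ep)$, formed from a triple over $F$ through $v_{0}$. By (\ref{sigma tau}), the factor is
$$
q^{-(\sigma+\tau)/2}x^{d_{O}}-q^{-\tau}=-q^{-\tau}(1-q^{-\kappa_{O}}x^{d_{O}}).
$$
By induction, $D\cdot\Lambda=0$.
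\end{proof}

We now lift $\mu I_{a}$ to the Grothendieck group, by a form of Denef's formula \cite{denef} which keeps track of the torsor.

\begin{prop}\label{denef}
There is a series $J\in K(\ci)[\![x]\!]$ whose trace function is $a\mapsto\mu I_{a}$ over every finite extension of $k$. There are monomials $T_{i}=q^{-s_{i}}x^{u_{i}}$, with $s_{i}\in\frac12\bz_{>0}$ and $u_{i}\ne0$ independent of $k$, with the following property. Put
$$
D_{0}=(1-q^{-n/2}x^{\delta})\prod_{i}(1-T_{i}^{m}),\qquad W=2m\sum_{i}s_{i}.
$$
Then $D_{0}J$ is a polynomial. Its coefficients are signed sums of sheaves of total rank at most $c$, with weights in $[-2n-W,0]$. Moreover $DJ$ is a polynomial, of degree at most that of $D$ in each variable.
\end{prop}

\begin{proof}
Multiplication by $\ep$ is the action of $\zeta(\ep)$, so it preserves $M(F)v$. Hence the integral (\ref{igusa}) is $(1-q^{-n/2}x^{\delta})^{-1}$ times the same integral over $(V-\{0\})(\co)$.

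Let $Y\to V-\{0\}$ be a log resolution of $f$ which is an isomorphism over $V^{\circ}$. Let $E_{i}$ be the components of the boundary. Let $u_{i}\in\bz_{\ge0}^{r}$ be the orders of $f_{1},\dots,f_{r}$ along $E_{i}$, let $k_{i}-1$ be the order of the Jacobian, and put $s_{i}=k_{i}-|u_{i}|/2$. For a set $B$ of indices, consider the points lying on exactly the $E_{i}$ with $i\in B$. Let $\widetilde E_{B}$ be the variety of such points together with a nonzero vector in each $\co(E_{i})$, $i\in B$. It has dimension $n$. An arc in $Y$ with contact orders $\nu\in\bz_{>0}^{B}$ has a leading term in $\widetilde E_{B}(k)$, and the arcs with a given leading term have volume $q^{-n-\sum\nu_{i}}$.

By Abhyankar's lemma, the $A$-torsor $M\to V^{\circ}$ extends to the $m$-th root stack $\mathcal{Y}$ of $Y$ along the $E_{i}$. On $\widetilde E_{B}$ the bundles $\co(E_{i})$ are trivialized, so the characters $\nu_{i}$ of $\mu_{m}$ provide $m$-th roots of them. This defines a morphism $\widetilde E_{B}\times B\mu_{m}\to\mathcal{Y}\to BA$, that is, a morphism $\phi_{B,\nu}:\widetilde E_{B}\to\ci$. It depends only on $\nu$ modulo $m$. An arc lifts to a map from the root stack of $\mathrm{Spec}\,\co$ to $\mathcal{Y}$, and its restriction to the closed gerbe is the map just defined. So the torsor of the arc is the image of its leading term under $\phi_{B,\nu}$. By change of variables, we can take
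\begin{equation}\label{J}
J=\frac{q^{-n}}{1-q^{-n/2}x^{\delta}}\sum_{B}\ \sum_{\nu\in\{1,\dots,m\}^{B}}[\phi_{B,\nu\,!}\,\ql]\prod_{i\in B}\frac{T_{i}^{\nu_{i}}}{1-T_{i}^{m}}.
\end{equation}

By proposition \ref{positive} and lemma \ref{denominator}, each $I_{a}$ converges at $x=(1,\dots,1)$. All the terms of (\ref{J}) have nonnegative traces. Choosing a finite field over which $\widetilde E_{\{i\}}$ has a point, we see that $s_{i}>0$.

The cohomology sheaves of $\phi_{B,\nu\,!}\ql$ have weights in $[0,2n]$. By constructibility their ranks are bounded independently of $p$. This gives the assertions on $D_{0}J$. Finally, (\ref{J}) has degree $\le0$ in each variable. So the polynomials of lemma \ref{denominator} have degree at most that of $D$ over every extension of $k$, and the last assertion follows.
\end{proof}

By (\ref{J}), the coefficient of $x^{u}$ in $I_{a}$ is $O(q^{-1/2})$ for $u\ne0$. This completes the proof of theorem \ref{main local}. We define $I_{a}^{\vee}$ as the trace of $J^{\vee}$ at $a$, divided by $\mu^{\vee}=\prod(1-q^{n_{i}})$.

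\section{Weights at the boundary of the open orbit}

For local systems of Kummer type, the weights of such extensions were studied by Gyoja \cite{gyoja}. We need a bound for all equivariant local systems.

\begin{prop}\label{weights}
Let $L$ be a local system of weight $0$ on $\ci$. Then $j_{!}L$ has weights in $[-w,0]$, and $j_{*}L$ has weights in $[0,w]$.
\end{prop}

\begin{proof}
By duality, it is enough to show that $j_{!}L$ has weights $\ge-w$. We may enlarge $k$ and work on one component $[V^{b}/M^{b}]$. Put $H=(M^{b})^{0}$, $U=V^{b}$ and $U^{\circ}=U\cap V^{\circ}$. Then $(H,U)$ consists of the parts of degree $0$ and $1$ for the reductive group $(G^{b})^{0}$, and $H$ acts on $U^{\circ}$ with finite stabilizers and open orbits. All $\Hom$ groups below are taken over $\bar k$. We ignore shifts of the form $[2i](i)$, which do not affect weights.

For a cocharacter $\lambda$ of $H$, let $\ind_{\lambda}$ be the pull-back and proper push-forward along
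$$
[U^{\lambda}/H^{\lambda}]\longleftarrow[U^{\lambda\ge0}/H^{\lambda\ge0}]\longrightarrow[U/H].
$$
We use a theorem of Lusztig \cite{lusztig}; see \cite[1.2(c), 1.5(a)]{ly} for large characteristic. Every simple $H$-equivariant perverse sheaf on $U$ is, up to shift, a summand of some $\mathcal{P}=\ind_{\lambda}(\mathcal{E})$. Here $\mathcal{E}$ is the extension by zero of a cuspidal local system on the open orbit of $U^{\lambda}$. Both $\mathcal{E}$ and the extension by zero $\mathcal{E}^{\vee}$ of the dual local system are intersection complexes, which we normalize to have weight $0$. A point $v$ of that orbit is distinguished in the Levi subgroup centralizing $\lambda$, and the grading of this Levi subgroup is the Jacobson--Morozov grading of $v$. So the identity component of the stabilizer $S\subset H^{\lambda}$ of $v$ is a central torus $S^{0}$, of dimension $z\le w$.

We claim that
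\begin{equation}\label{hom pure}
\Hom^{i}_{H}(\mathcal{P},j_{!}L)\ \text{ is pure of weight }i-z.
\end{equation}
The right adjoint of $\ind_{\lambda}$ is $!$-restriction to $U^{\lambda\ge0}$ followed by $\pr_{*}$. By Braden's theorem \cite{braden,dg}, it is also $*$-restriction to $U^{\lambda\le0}$ followed by $\pr_{!}$. Put $\Omega=(v+U^{\lambda<0})\cap U^{\circ}$ and $L'=L\otimes\mathcal{E}_{v}^{\vee}$. Since $\mathcal{E}$ is an extension by zero, we obtain
$$
\Hom^{i}_{H}(\mathcal{P},j_{!}L)=H^{i}\big(BS,R\Gamma_{c}(\Omega,L')\big).
$$
For large $l$, the corresponding group for $S^{0}$ is the $H_{c}^{i}$ of $\big(\Omega\times(\mathbf{A}^{l}-\{0\})^{z}\big)/S^{0}$. This space is fibered over the Deligne--Mumford stack $[\Omega/S^{0}]$. In degrees less than $2l$, the compactly supported cohomology of the fiber is $\ql$, placed in degree $z$ and of weight $0$. Taking invariants under $S/S^{0}$, we get
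$$
\Hom^{i}_{H}(\mathcal{P},j_{!}L)=H_{c}^{i-z}([\Omega/S],L')=H_{c}^{i-z}\big([U^{\circ}/H],\,L\otimes\ind_{-\lambda}(\mathcal{E}^{\vee})\big).
$$
The complex $\ind_{-\lambda}(\mathcal{E}^{\vee})$ is pure of weight $0$, and $[U^{\circ}/H]$ is the classifying stack of a finite group. This proves (\ref{hom pure}).

Let $n'=\dim U$, and let $n'-y$ be the lowest weight of the perverse sheaf $j_{!}L[n']$. Choose a simple summand $\Sigma$, over $\bar k$, of the lowest step of the weight filtration, and give it a Frobenius structure of weight $0$. The weight $n'-y$ then occurs in $\Hom_{H}(\Sigma,j_{!}L[n'])$. Now $\Sigma$ occurs in some ${}^{p}H^{i}(\mathcal{P})$, with a multiplicity space of weight $i$. The perverse filtration of $\mathcal{P}$ is stable under Frobenius and splits over $\bar k$. So the weight $n'-y-i$ occurs in $\Hom_{H}^{n'-i}(\mathcal{P},j_{!}L)$. By (\ref{hom pure}), $y=z\le w$.
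\end{proof}

\section{The cohomology with two marked points}\label{marked}

In this section we fix two distinct rational points $\infty,\infty'$ of $C$, with local coordinates.

\subsection{The moduli stacks}

For $T\subset\{\infty,\infty'\}$, let $\cc_{T}$ be the $m$-th root stack of $C$ along $T$. Consider the maps $(E,s):\cc_{T}\to\xx$ which send the generic point to $BA$, and whose restrictions to the gerbes over $T$ lie in $\cj$. The $\chi_{i}$ are trivial on $A$, so $f_{i}(s)$ descends to a section of a line bundle on $C$. Let $\cq_{d}^{T}$ be the stack of such maps for which its divisor has degree $d_{i}$ for all $i$. Thus $\cq_{d}^{\emptyset}=\cq_{d}$. We have morphisms
$$
\pi:\cq^{T}_{d}\to C^{(d)}:=\prod_{i}\Sym^{d_{i}}C,\qquad \ev:\cq_{d}^{T}\to\cj^{T}.
$$
The evaluation at a point of $T$ lies in $\ci$ exactly when the divisors avoid that point. The next statement is standard in the theory of quasimaps \cite{cck,chang}. We include a proof, which is also valid over the ring of Witt vectors of $\bar k$.

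\begin{prop}\label{smooth}
The morphism $\ev$ is smooth. The stack $\cq_{d}^{T}$ is a smooth proper Deligne--Mumford stack, of pure dimension $|d|$ if it is nonempty.
\end{prop}

\begin{proof}
The stack is algebraic, being open in the stack of sections of a vector bundle over the moduli stack of $M$-bundles. Its automorphism groups embed in $A$. Deformations are governed by the complex $\km_{E}\to V_{E}$ in degrees $-1,0$. This map is generically bijective, so the complex is quasi-isomorphic to a torsion sheaf. Its $H^{1}$ vanishes, and so does the $H^{1}$ of its twist by the ideal of the gerbes. Hence $\ev$ is smooth. Therefore $\cq_{d}^{T}$ is smooth and $\ev^{-1}(\ci^{T})$ is dense in it. On this open substack the torsion sheaf has length $|d|$, which gives the dimension.

For boundedness, fix a faithful self-dual representation $\varrho$ of $M$. The map $M\to V^{\circ}$ is finite. So for some $l$, the products of $f^{l}$ with the matrix coefficients of $\varrho$ are integral over the coordinate ring of $V$. Given $(E,s)$, pass to a finite cover of $\cc_{T}$ by a smooth curve which trivializes the generic $A$-torsor. There $E$ has a generic trivialization in which $s=e$. By integrality, $\varrho_{E}$ is contained in $\varrho\otimes\co(l\,\mathrm{div}f(s))$. Thus $\varrho_{E}$ has degree $0$ on $\cc_{T}$, and its subbundles have slope at most $l|d|$. So the bundles $E$ form a bounded family.

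For properness, take a point over the fraction field of a discrete valuation ring $R$. After adjoining an $m$-th root of a uniformizer, the generic $A$-torsor extends over the generic point of the special fiber, by Abhyankar's lemma. We get a map to $\xx$ defined outside finitely many closed points of the regular surface $(\cc_{T})_{R}$. The bundle $E$ extends uniquely across these points \cite[Thm.~6.13]{cts}, and so does $s$. Isomorphisms extend uniquely by the same two steps, since $A$ is finite and $M$ is affine.
\end{proof}

From now on $T=\{\infty,\infty'\}$ and $C^{\circ}=C-T$. For points $a,a'$ of $\ci$, put
$$
\cf_{a,a'}=\ev^{*}(j_{!}L_{a}\boxtimes j_{*}L_{a'})\quad\text{on }\cq_{d}^{T}.
$$

\begin{prop}\label{middle}
The cohomology of $\cf_{a,a'}$ vanishes outside degree $|d|$. The space
$$
\cn_{d}(a,a')=H^{|d|}\big(\cq^{T}_{d,\bar k},\cf_{a,a'}\big)(|d|/2)
$$
has weights in $[-w,w]$.
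\end{prop}

\begin{proof}
We first show that $\pi$ is semismall over $(C^{\circ})^{(d)}$. Consider a divisor $\sum_{i=1}^{l}u_{i}z_{i}$, with distinct points $z_{i}$ and $u_{i}\in\bz_{\ge0}^{r}-\{0\}$. Divisors of this type form a stratum of dimension $l$. By Beauville--Laszlo gluing, a point of the fiber is an $A$-torsor on $C^{\circ}-\{z_{i}\}$ together with a point of each $X_{a_{i},u_{i}}$, where $a_{i}$ is the local torsor at $z_{i}$. The weighted number of such torsors stays bounded when the finite field grows. By theorem \ref{main local} and the Lang--Weil estimate, the fiber has dimension at most $(|d|-l)/2$. This is semismallness.

So the restriction $\mathcal{K}$ of $\pi_{*}\cf_{a,a'}[|d|]$ to $(C^{\circ})^{(d)}$ is perverse. Let $\iota$ and $\iota'$ be the affine open immersions of $(C^{\circ})^{(d)}$ into $(C-\infty')^{(d)}$ and $(C-\infty)^{(d)}$. By the K\"unneth formula, the smoothness of $\ev$ and the properness of $\pi$,
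\begin{equation}\label{two ways}
R\Gamma(\cq_{d}^{T},\cf_{a,a'})[|d|]=R\Gamma\big((C-\infty')^{(d)},\iota_{!}\mathcal{K}\big)=R\Gamma_{c}\big((C-\infty)^{(d)},\iota'_{*}\mathcal{K}\big).
\end{equation}
Both varieties are affine and both complexes are perverse. By Artin's theorem, the middle term lies in degrees $\le0$ and the last in degrees $\ge0$.

By proposition \ref{weights}, $\cf_{a,a'}$ has weights in $[-w,w]$. The second assertion follows because $\cq_{d}^{T}$ is proper.
\end{proof}

\subsection{The dimension of the cohomology}

Let us identify the geometric points of $\ci$ with the conjugacy classes of $A$, by choosing a generator of $\mu_{m}$. For $b\in A$, let $X_{b,u}^{\bc}$ be the complex variety analogous to $X_{a,u}$, for the torsor over $\bc(\!(\ep)\!)$ with monodromy $b$. Write $\chi$ for the Euler characteristic with compact support, and define two central elements of $\bz[A][\![x]\!]$:
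$$
\gamma(x)=\sum_{b,\,u}\chi(X^{\bc}_{b,u})\,x^{u}\,b,\qquad \Theta(x)=\gamma(x)^{-2}\sum_{\alpha,\beta\in A}\alpha\beta\alpha^{-1}\beta^{-1}.
$$
The constant term of $\gamma$ is $1$, so $\Theta$ is well defined. It depends only on $(G,\zeta)$.

\begin{prop}\label{euler}
The series $\sum_{d}(-1)^{|d|}\dim\cn_{d}(a,a')\,x^{d}$ is the coefficient of $1\in A$ in
$$
\Theta(x)^{g}\cdot a\cdot\sum_{b\in A}ba'b^{-1}.
$$
Moreover, $\Theta$ is a polynomial, of degree at most $2\delta_{i}$ in $x_{i}$. In particular $\cn_{d}=0$ unless $d_{i}\le2g\delta_{i}$ for all $i$, and $\sum_{d}\dim\cn_{d}(a,a')\le c^{g+1}$.
\end{prop}

\begin{proof}
There are finitely many complexes $j_{!}L_{a}$, $j_{*}L_{a}$, and they come from characteristic $0$. Outside finitely many primes they are locally acyclic over the base and commute with base change \cite{finitude}. Lift $(C,\infty,\infty')$ to the Witt vectors of $\bar k$. By proposition \ref{smooth}, $\cf_{a,a'}$ lifts to a locally acyclic complex on a proper stack. So its cohomology has the same dimension on both fibers, and we may work over $\bc$.

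Let $Y_{d}$ be the fiber of $\ev$ over $(a,a')$. It is an algebraic space. On a complex variety, $\iota'_{*}\mathcal{K}$ and $\iota'_{!}\mathcal{K}$ have the same Euler characteristic. So (\ref{two ways}) gives $(-1)^{|d|}\dim\cn_{d}(a,a')=\chi(Y_{d})$.

The fiber of $Y_{d}$ over $\sum_{i=1}^{l}u_{i}z_{i}$ is a disjoint union of products $\prod X^{\bc}_{b_{i},u_{i}}$. It is indexed by the $A$-covers of $C^{\circ}-\{z_{i}\}$ framed at $\infty$ and $\infty'$, that is, by the solutions in $A^{2g+l+1}$ of
$$
\prod_{i=1}^{g}[\alpha_{i},\beta_{i}]\cdot b_{1}\cdots b_{l}\cdot a\cdot ba'b^{-1}=1.
$$
The space of $l$ distinct ordered points of $C^{\circ}$ has Euler characteristic $l!\binom{-2g}{l}$. Summing over $l$ and the $u_{i}$ produces the factor $\sum_{l}\binom{-2g}{l}(\gamma-1)^{l}=\gamma^{-2g}$. This proves the formula.

For the assertion on $\Theta$, it is now enough to take $g=1$ and $a'=1$, and to show that $\chi(Y_{d})=0$ when $d_{i}>2\delta_{i}$ for some $i$. As $a'=1$, the stack structure at $\infty'$ can be dropped. The framing at $\infty$ identifies $E$ with a fixed bundle on the gerbe and prescribes the value of $s$ there. Extend this identification to a large infinitesimal neighborhood of the gerbe. This replaces $Y_{d}$ by a torsor under a unipotent group, so $\chi$ is unchanged, and it makes the rigidified bundles $E$ form an algebraic space. It suffices to show that the fiber over each such $E$ has $\chi=0$.

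The values $s(\infty')$ of the sections with the prescribed value at $\infty$ form an affine subspace $\mathcal{A}$ of $V_{E}|_{\infty'}\cong V$, which we may assume nonempty. The fiber is a finite \'etale cover of an affine space bundle over $\mathcal{A}\cap V^{\circ}$. So we must show that $\chi(\mathcal{A}\cap V^{\circ})=0$.

Let $\Xi\subset V^{*}$ be the space of linear forms which are constant on $\mathcal{A}$. By Serre duality on the root stack, it consists of the residues at $\infty'$ of the sections $\tilde\xi$ of $V_{E}^{*}\otimes\omega$, where $\omega=\omega_{C}(\infty+\infty')$ has degree $2$. The Chevalley involution gives a relative invariant $f_{i}^{\vee}$ on $V^{*}\cong\kg_{-1}$, of degree $\delta_{i}$ and character $\chi_{i}^{-1}$. Then $f_{i}^{\vee}(\tilde\xi)$ is a section of a line bundle of degree $2\delta_{i}-d_{i}<0$, so it vanishes. Hence no $\xi\in\Xi$ lies in the open orbit of $V^{*}$.

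Each $\xi\in\Xi$ is therefore fixed by a nontrivial cocharacter of $M$, constructed like $\lambda_{O}$. This cocharacter acts without fixed points on the level sets of $\xi$ in $V^{\circ}$, so they have $\chi=0$. In particular $\chi(V^{\circ})=0$. Fix $v_{0}\in\mathcal{A}$ and consider
$$
\{(v,\xi)\in V^{\circ}\times\Xi\mid\xi(v-v_{0})=1\}.
$$
Projecting to $\Xi$ shows that this variety has $\chi=0$. It is also an affine space bundle over $V^{\circ}-\mathcal{A}$. So $\chi(V^{\circ}-\mathcal{A})=0$, and $\chi(\mathcal{A}\cap V^{\circ})=0$.
\end{proof}

\section{Rationality from duality}\label{duality}

Let $z=\sum_{d}[R\Gamma(\cq_{d,\bar k},\ql)]\,q^{-|d|/2}x^{d}\in K(k)[\![x]\!]$. Its trace is $Z(x)$. The spaces $\cn_{d}(a,a')$ are functorial in $(a,a')$, so they form a sheaf $\cn_{d}$ on $\ci\times\ci$. Put $N=\sum_{d}(-1)^{|d|}[\cn_{d}]x^{d}$, and let $N_{a,a'}$ be its trace function.

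\begin{thm}\label{factorization}
Suppose that $C$ has two rational points. Then, in $K(k)[\![x]\!]$,
$$
\mu\,\mu^{\vee}z=\int_{\ci\times\ci}(J\boxtimes J^{\vee})\cdot N .
$$
\end{thm}

\begin{proof}
Let $z^{!}$ and $z^{*}$ be the series in $K(\ci)[\![x]\!]$ whose coefficients of $x^{d}$ have the stalks
$$
R\Gamma\big(\cq_{d}^{\{\infty'\}},\ev^{*}j_{!}L_{a'}\big)(|d|/2)\quad\text{and}\quad R\Gamma\big(\cq_{d}^{\{\infty'\}},\ev^{*}j_{*}L_{a'}\big)(|d|/2)
$$
at $a'$. By proposition \ref{smooth} and Poincar\'e duality, $z^{\vee}=z$ and $(z^{!})^{\vee}=z^{*}$.

The restriction of a point of $\cq_{d}(k)$ to $C-\infty'$ extends uniquely to a map from $\cc_{\{\infty'\}}$ which sends the gerbe to $BA$. Its evaluation $a'\in\ci(k)$ is the local torsor at $\infty'$. By gluing, a point of $\cq_{d}(k)$ is the same as such a map, of degree $d-u$ for some $u$, together with a point of $X_{a',u}$. This holds over every finite extension of $k$, so the trace formula gives
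\begin{equation}\label{first}
\mu z=\int_{\ci}J\cdot z^{!}.
\end{equation}
Now apply the same gluing at $\infty$ to the points of $\cq_{d}^{\{\infty'\}}$, weighted by the trace function of $\ev^{*}j_{*}L_{a'}$. The gluing does not change the evaluation at $\infty'$. With proposition \ref{middle}, we obtain
\begin{equation}\label{second}
\mu z^{*}=\int_{\ci}J\cdot N,
\end{equation}
the integral being over the first factor of $\ci\times\ci$. The dual of (\ref{first}) reads $\mu^{\vee}z=\int J^{\vee}\cdot z^{*}$. It remains to substitute (\ref{second}).
\end{proof}

Define the \emph{size} of a class in $K(k)$ to be the number of its Frobenius eigenvalues after cancellation, counted with the absolute values of their multiplicities. The size of a polynomial is the sum of the sizes of its coefficients.

Given finitely many classes, distinct eigenvalues have distinct $l$-th powers for every large prime $l$. Restriction to $\mathbb{F}_{q^{l}}$ then preserves their sizes and their weights, and in particular detects their vanishing. Every curve has two rational points over such a field. So in proving statements about sizes, weights or vanishing, we may assume that theorem \ref{factorization} applies.

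\begin{proof}[Proof of theorem \ref{main global}]
The formula for $Z$ is the trace of theorem \ref{factorization}. The properties of $N_{a,a'}$ are propositions \ref{middle} and \ref{euler}. Multiply the identity of theorem \ref{factorization} by $DD^{\vee}$. By proposition \ref{denef}, the series $DJ$ and $D^{\vee}J^{\vee}$ are polynomials of degree at most that of $D$. So $\mu\mu^{\vee}DD^{\vee}z$ is a polynomial of the stated degree. By the preceding remark this holds for every curve, and we take traces.
\end{proof}

\begin{proof}[Proof of theorem \ref{main bound}]
Consider $\Pi=\mu\mu^{\vee}D_{0}D_{0}^{\vee}\,z$. When theorem \ref{factorization} applies,
$$
\Pi=\int_{\ci\times\ci}\big(D_{0}J\boxtimes(D_{0}J)^{\vee}\big)\cdot N .
$$
By propositions \ref{denef} and \ref{euler}, this is a polynomial of size at most $c^{g+1}$. By propositions \ref{denef} and \ref{middle}, the three factors have weights at most $0$, $2n+W$ and $w$. These conclusions on $\Pi$ hold for every curve, by the remark above. So on the torus $|x_{i}|=1$,
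$$
|\mathrm{tr}\,\Pi(x)|\le c^{g+1}q^{(2n+W+w)/2}.
$$
On the same torus, since the $s_{i}$ are at least $\frac12$,
$$
|\mu D_{0}(x)|\ge c^{-1},\qquad|\mu^{\vee}|\ge c^{-1}q^{(n+w)/2},\qquad|D_{0}^{\vee}(x)|\ge c^{-1}q^{(n+W)/2}.
$$
The powers of $q$ cancel in the quotient, and the theorem follows.
\end{proof}

We record two consequences in the case of one variable, which includes $G_{2}(a_{1})$, $F_{4}(a_{3})$ and $E_{8}(a_{7})$.

\begin{cor}\label{count}
Suppose that $r=1$.
\begin{enumerate}
\item For every $d\ge0$, with $x_{0}$ running over the zeros of $D^{\vee}$,
$$
\Big|\,|\cq_{d}(k)|+q^{d/2}\sum_{x_{0}}\mathop{\mathrm{Res}}_{x=x_{0}}\frac{Z(x)}{x^{d+1}}\,\Big|\le c^{g+1}q^{d/2}.
$$
\item The Betti numbers of all the $\cq_{d}$ are determined by those for $d\gg0$, together with the Euler characteristics of the $\cq_{d}$.
\end{enumerate}
\end{cor}

\begin{proof}
As $\kappa_{O}>0$, the zeros of $D^{\vee}$ lie inside the unit circle and those of $D$ lie outside. The first assertion is the residue theorem on this circle.

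For the second, apply the homomorphism $K(k)\to\bz[t^{\pm1}]$ which sends an eigenvalue of weight $i$ to $t^{i}$. By purity, $z$ becomes
$$
B(x,t)=\sum_{d,\,i}(-1)^{i}b_{i}(\cq_{d})\,t^{i-d}x^{d}.
$$
Euclidean division by $DD^{\vee}$ gives $B=B_{0}+B_{1}$, where $B_{0}$ vanishes at $x=\infty$ and $B_{1}\in\bz[t^{\pm1}][x]$. The rational function $B_{0}$ is determined by the coefficients of $B$ with $d\gg0$. By the weight bound for $\Pi$, the function $B$ has degree $\le0$ in $t$. So $B_{0}$ determines the terms of $B_{1}$ with positive powers of $t$. The symmetry $t\mapsto t^{-1}$ gives those with negative powers, and the value at $t=1$ gives the rest.
\end{proof}

\begin{rem}
A bound which is uniform in $q$ has to be exponential in $g$. For $G=\mathrm{PGL}_{2}$ and a Hermitian curve, where $g$ is about $q/2$, the numerator of $Z$ is $(1+x)^{2g}$. For a fixed $q$, theorem \ref{main bound} gives the exponent $\log_{q}c$ in the genus aspect, and we claim nothing stronger.
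\end{rem}

\begin{rem}
These results do not yet determine the number of Hitchin bundles for a general group, because the orbits which are not distinguished contribute as well. For those, the generic stabilizer has positive dimension. The fibers of $\pi$ then involve moduli of bundles under this stabilizer, such as Prym varieties, and the proof of proposition \ref{middle} no longer applies.
\end{rem}

\begin{thebibliography}{FHW}

\bibitem[B]{beilinson} A. Beilinson, \textit{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289, Springer, 1987, 27--41.

\bibitem[BBD]{bbd} A. Beilinson, J. Bernstein, P. Deligne, \textit{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BK]{bk} Y. Benoist, T. Kobayashi, \textit{Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. 17 (2015), 3015--3036.

\bibitem[Br]{braden} T. Braden, \textit{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003), 209--216.

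\bibitem[Cha]{chang} K. Chang, \textit{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, arXiv:2306.10446.

\bibitem[CL]{cl} P.-H. Chaudouard, G. Laumon, \textit{Sur le comptage des fibr\'es de Hitchin nilpotents}, J. Inst. Math. Jussieu 15 (2016), 91--164.

\bibitem[Che]{chen} Z. Chen, \textit{On the local behavior of weighted orbital integrals and the affine Springer fibers}, arXiv preprint, 2021.

\bibitem[CCK]{cck} D. Cheong, I. Ciocan-Fontanine, B. Kim, \textit{Orbifold quasimap theory}, Math. Ann. 363 (2015), 777--816.

\bibitem[CKM]{ckm} I. Ciocan-Fontanine, B. Kim, D. Maulik, \textit{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014), 17--47.

\bibitem[CM]{cm} D. Collingwood, W. McGovern, \textit{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[CS]{cts} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, \textit{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979), 105--134.

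\bibitem[D1]{finitude} P. Deligne, \textit{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[D2]{weil2} P. Deligne, \textit{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[De]{denef} J. Denef, \textit{On the degree of Igusa's local zeta function}, Amer. J. Math. 109 (1987), 991--1008.

\bibitem[DG]{dg} V. Drinfeld, D. Gaitsgory, \textit{On a theorem of Braden}, Transform. Groups 19 (2014), 313--358.

\bibitem[FHW]{fhw} T. Finis, W. Hoffmann, S. Wakatsuki, \textit{The subregular unipotent contribution to the geometric side of the Arthur trace formula for the split exceptional group $G_{2}$}, in Geometric aspects of the trace formula, Springer, 2018.

\bibitem[GW]{gw} D. Gaiotto, E. Witten, \textit{$S$-duality of boundary conditions in $N=4$ super Yang--Mills theory}, Adv. Theor. Math. Phys. 13 (2009), 721--896.

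\bibitem[Gy]{gyoja} A. Gyoja, \textit{Mixed Hodge theory and prehomogeneous vector spaces}, RIMS K\^oky\^uroku 999 (1997).

\bibitem[H]{hoffmann} W. Hoffmann, \textit{The trace formula and prehomogeneous vector spaces}, in Families of automorphic forms and the trace formula, Springer, 2016; arXiv:1412.8673.

\bibitem[HL]{hl} R. Hough, E. H. Lee, \textit{Subconvexity of Shintani's zeta function}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[I]{igusa} J.-I. Igusa, \textit{Some results on $p$-adic complex powers}, Amer. J. Math. 106 (1984), 1013--1032.

\bibitem[L]{lusztig} G. Lusztig, \textit{Study of perverse sheaves arising from graded Lie algebras}, Adv. Math. 112 (1995), 147--217.

\bibitem[LY]{ly} G. Lusztig, Z. Yun, \textit{$\mathbf{Z}/m$-graded Lie algebras and perverse sheaves, I}, Represent. Theory 21 (2017), 277--321; arXiv:1602.05244.

\bibitem[SS]{ss} M. Sato, T. Shintani, \textit{On zeta functions associated with prehomogeneous vector spaces}, Ann. of Math. 100 (1974), 131--170.

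\bibitem[Sc]{schiffmann} O. Schiffmann, \textit{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016), 297--362.

\end{thebibliography}
\end{document}
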